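\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\bI}{\mathbf{I}}
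\newcommand{\bJ}{\mathbf{J}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Components of Spaces of Representations at Infinity]
{Components of Spaces of Surface Group Representations in $\PGL(n,\R)$
Meet at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq 3$ and a closed oriented surface $X$ of genus at least two, we
study how the connected components of the moduli space of representations of
$\pi_1X$ in $\PGL(n,\R)$ meet in the Weyl chamber length compactification.
We prove that the boundary of the Hitchin component is contained in the
boundary of every other component, as a closed nowhere dense subset. In
particular, the compactification is connected. This extends to higher rank a
theorem of Wolff about $\PSL(2,\R)$.

The proof consists in folding degenerating Hitchin representations along a
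geodesic lamination, and in controlling the resulting cancellations by means
of total positivity.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix a closed oriented surface $X$ of genus $g\geq 2$, write $\Gamma=\pi_1X$,
and consider the moduli space
$$\cR=\Hom^{\mathrm{red}}(\Gamma,\PGL(n,\R))/\PGL(n,\R)$$
of reductive representations. For $n\geq 3$ its connected components have
been counted by locating the local minima of the Hitchin functional on the
moduli space of Higgs bundles. There are $3$ of them if $n$ is odd, by
Hitchin \cite{Hit}, and $2^{2g+1}+2$ if $n$ is even, by Oliveira \cite{Oli}.
One of them, the Hitchin component $\Hit$, generalizes Teichm\"uller space.
The subject of this paper is the relative position of these components at
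infinity.

Thurston's compactification of Teichm\"uller space was extended to all of
$\cR$ by Parreau \cite{Par}. In this \emph{Weyl chamber length
compactification} $\overline\cR$, a point at infinity records the relative
growth rates of the eigenvalues of all elements of $\Gamma$ along a divergent
sequence of representations. Each component $\cC$ thus acquires a boundary
$\partial\cC$, and one asks whether the invariants which separate the
components still separate their boundaries.

For $n=2$ the answer is due to Wolff \cite[Theorem 1.1]{Wol}. He proved, for
$g\geq 4$, that Thurston's boundary is a closed nowhere dense subset of the
boundary of each non-Teichm\"uller component of the space of representations
in $\PSL(2,\R)$. This is in contrast with the real spectrum compactification
studied by Burger, Iozzi, Parreau and Pozzetti, which keeps the components
apart (see \cite[\S 1]{BIPP2}). In higher rank, the work on boundaries has
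concentrated on components made of discrete and faithful representations. The
closest result that we know of is by Ouyang and Tamburelli \cite{OT}. Using a
different compactification, defined by induced metrics on maximal surfaces,
they show that the Hitchin and Gothen components for $\mathrm{Sp}(4,\R)$ have
the same boundary. As far as we know, the question for $\overline\cR$ was open
for every $n\geq 3$. We answer it in all these ranks and in all genera (see
Theorem \ref{main}):

\begin{theorem}\label{main-intro}
Let $n\geq 3$ and $g\geq 2$, and let $\cC\neq\Hit$ be a connected component
of $\cR$. Then $\partial\Hit$ is a closed nowhere dense subset of
$\partial\cC$.
\end{theorem}

So every degeneration of Hitchin representations can be imitated, on all
elements of $\Gamma$ at once, in any other component. The global consequence
is the following (see Corollary \ref{connected}):

\begin{theorem}
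For $n\geq 3$ the space $\overline\cR$ is connected, and the intersection of
the closures of all the components of $\cR$ is $\partial\Hit$.
\end{theorem}

For $n=2$ the mapping class group acts minimally on Thurston's boundary, so a
single common point already gives the inclusion. In higher rank the action on
$\partial\Hit$ need not be minimal \cite{BIPP1}, and we have to work near an
arbitrary boundary point. We take a Hitchin sequence converging to it, shear
it by a relatively small amount along a maximal lamination, and insert
diagonal matrices of signs along the leaves. The signs can be chosen so as to
land in any given component. The traces of the new representations are
approximated by finite sums whose terms differ from those of a Hitchin
representation only by signs. Total positivity forces the dominant terms to
form a lattice, and it follows that for generic shears there is only one of
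them. Nothing cancels, and this gives the inclusion. To prove nowhere density
we show that a cancellation does occur in every open set of shears, and that
it produces a limit which no Hitchin sequence can have.

The deformations that we use are not new. For $n=2$ they belong to Bonahon's
theory of shearing and bending \cite{Bon}, and Gu\'eritaud, Kassel and Wolff
\cite{GKW} use folding to reach all the non-extremal Euler classes. In higher
rank they are instances of the shearing of Bonahon and Dreyer \cite{BD} and of
the generalized bending of Maloni, Martone, Mazzoli and Zhang \cite{MMMZ}.
Expansions with non-negative terms go back to Fock and Goncharov \cite{FG}.
Barman and Gupta \cite{BG1,BG2} use them, together with finite approximations,
to prove that bent representations are dominated by Hitchin ones (see also
\cite{Gup}); our inclusion is an asymptotic case of equality in that
domination. For $n=3$ and punctured surfaces, Parreau \cite{Par2} computes
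limit lengths from the sizes of the Fock--Goncharov parameters in an open
cone. The remark that the maximizers of a supermodular function form a lattice
is classical in optimization \cite{Top}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Representations of $\pi_1X$ and their length functions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Topological invariants and connected components}

Throughout, $n\geq 3$ and $G=\PGL(n,\R)$. Elements of $G$ are represented, up
to sign, by matrices of determinant $\pm1$.

Let $\rho:\Gamma\to G$ be a representation, and let $A_i,B_i$ represent the
images of a standard system of generators. For $n$ even, the sign of the
determinant defines a class $\mu_1(\rho)\in H^1(X,\Z_2)$, and
$$\delta(\rho)=\prod_{i=1}^g[A_i,B_i]\in\{\pm I\}$$
is the obstruction to lifting $\rho$ to a linear representation. For $n$ odd
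we have $G=\SL(n,\R)$, and we put $\mu_1=0$ and $\delta=I$. If $\mu_1=0$ and
$\delta=I$, then $\rho$ lifts to $\SL(n,\R)$, and the same product of
commutators, computed in the universal cover of $\SL(n,\R)$, defines
$w_2(\rho)\in\Z_2$. The \emph{type} of $\rho$ consists of $\mu_1$, $\delta$
and, when it is defined, $w_2$. It is locally constant on $\Hom(\Gamma,G)$.
Hitchin representations have $\mu_1=0$ and $\delta=I$.

\begin{theorem}[\textbf{Hitchin} \cite{Hit} for $n$ odd, \textbf{Oliveira}
{\cite[Theorem 10.2]{Oli}} for $n$ even]\label{components}
Two connected components of $\cR$ which are different from $\Hit$ and have the
same type are equal.
\end{theorem}

A representation has the same type and the same eigenvalues as its
semisimplification, and one of them is Hitchin if and only if the other is. We
say that a representation lies in $\cC$ if its semisimplification does.

\subsection{The Weyl chamber length compactification}

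For $A\in G$, let $\lambda(A)\in\R^n$ be the list of the logarithms of the
moduli of its eigenvalues, in non-increasing order. The \emph{length function}
of $\rho$ is $\lambda\circ\rho$. Functions $L=(L_1,\dots,L_n):\Gamma\to\R^n$
are given the topology of pointwise convergence, and $[L]$ denotes the class
of $L\neq0$ modulo positive scalars.

\begin{definition}
The \emph{boundary} $\partial\cC$ of a component $\cC$ is the set of classes
$[L]$ of non-zero limits $L=\lim t_j^{-1}\lambda\circ\rho_j$, where $\rho_j$
lies in $\cC$ and $t_j\to+\infty$.
\end{definition}

By a diagonal argument, $\partial\cC$ is closed in the space of all classes.
The compactification of \cite{Par} is
$\overline\cR=\cR\sqcup\bigcup_\cC\partial\cC$, and the closure of $\cC$ in it
is $\cC\sqcup\partial\cC$. Let $d(\rho)$ be the infimum, over the symmetric
space of $G$, of the displacement of a fixed finite generating set. It is
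proved in \cite{Par} that if $d(\rho_j)\to\infty$, then a subsequence of
$d(\rho_j)^{-1}\lambda\circ\rho_j$ has a non-zero limit. Hence, in the
definition above, $d(\rho_j)=O(t_j)$, and after conjugating each $\rho_j$ we
have
\begin{equation}\label{growth}
\log\|\rho_j(\gamma)\|=O(t_j)\quad\text{for every }\gamma\in\Gamma.
\end{equation}

\begin{notation}
Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. Once the scale
$t=(t_j)$ is given, the \emph{order} of a sequence $x=(x_j)$ of numbers,
vectors or matrices is
$$v(x)=\lim_\omega\, t_j^{-1}\log\|x_j\|\in[-\infty,+\infty].$$
We call $x$ \emph{moderate} if $v(x)<+\infty$. The index $j$ is usually
omitted, and statements about signs are meant for $\omega$-almost all $j$. For
moderate numbers, $v(xy)=v(x)+v(y)$ and $v(x+y)\leq\max(v(x),v(y))$, with
equality if $v(x)\neq v(y)$ or if $x$ and $y$ have the same sign.
\end{notation}

A sequence $\rho$ of representations is \emph{moderate} if every
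$\rho(\gamma)$ is. In that case we put
$L^\rho=\lim_\omega t_j^{-1}\lambda\circ\rho_j$. As $\Gamma$ is countable,
this is the limit of a subsequence, so $[L^\rho]\in\partial\cC$ whenever
$L^\rho\neq0$ and the $\rho_j$ lie in $\cC$. By \eqref{growth}, every point of
$\partial\cC$ arises in this way. By the usual Newton polygon argument,
$L^\rho(\gamma)$ is determined by the orders $v(\tr\Lambda^k\rho(\gamma))$ of
the coefficients of the characteristic polynomial.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hitchin representations and total positivity}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Adapted bases}

Choose a hyperbolic metric on $X$, so that $\Gamma$ acts on $\HH^2$ and on its
boundary $S^1$. Geodesics of $\HH^2$ will be co-oriented, and $\bar e$ is $e$
with the opposite co-orientation. Someone crossing $e$ in the positive
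direction sees an endpoint $e^l$ on the left, an endpoint $e^r$ on the right
and, between them, an open arc of $S^1$, the \emph{front arc} of $e$. We write
$e<f$ if the front arc of $f$ is properly contained in that of $e$.

A matrix is \emph{totally non-negative} if all its minors are non-negative.
Let $U^+_{>0}$ (resp.\ $U^-_{>0}$) be the semigroup of upper (resp.\ lower)
unitriangular matrices whose minors are positive unless they vanish by
triangularity. Let $F_+$ (resp.\ $F_-$) be the flag fixed by the upper (resp.\
lower) triangular matrices. Then $U^-_{>0}F_+=U^+_{>0}F_-$, by \cite{Lus}.

Let $\cH$ be a connected component of $\Hom(\Gamma,G)$ lying over $\Hit$. We
use the following results of Labourie \cite{Lab} and of Fock and Goncharov
\cite{FG} about $\rho\in\cH$.
\begin{itemize}
\item For $\gamma\neq1$, the eigenvalues of $\rho(\gamma)$ are real, distinct
and of the same sign.
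\item There is a $\rho$-equivariant map $\xi$ from $S^1$ to the space of
complete flags which takes the attracting fixed point of $\gamma$ to the
attracting flag of $\rho(\gamma)$.
\item The images under $\xi$ of four distinct points, cyclically ordered in
either direction, have the form $b\cdot(F_+,uF_+,uu'F_+,F_-)$ with $b\in G$
and $u,u'\in U^-_{>0}$. In particular, distinct points have transverse flags.
\end{itemize}

\begin{lemma}\label{adapted}
For each geodesic $e$ there is $b_e\in G$, unique up to right multiplication
by positive diagonal matrices, such that $\xi(e^l)=b_eF_+$, $\xi(e^r)=b_eF_-$
and $\xi$ maps the front arc of $e$ into $b_eU^-_{>0}F_+$. If $e<f$, then
$b_e^{-1}b_f$ is represented by a totally non-negative matrix. This matrix is
upper triangular if $e^l=f^l$, is lower triangular if $e^r=f^r$, and has
positive entries otherwise.
\end{lemma}
\begin{proof}
The flags at the endpoints determine $b_e$ up to diagonal matrices, and the
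flag at one point of the front arc fixes the signs. The third property shows
that any two such points give the same signs. If $e^r=f^r$ and
$\xi(f^l)=b_euF_+$ with $u\in U^-_{>0}$, the same property shows that we may
take $b_f=b_eu$. Symmetrically, if $e^l=f^l$ we may take
$b_f\in b_eU^+_{>0}$. In the remaining case, pass through the geodesic with
endpoints $f^l$ and $e^r$.
\end{proof}

We regard $b_e$ as a basis, and call it \emph{adapted} to $e$. The lemma has
the following consequence.
\begin{equation}\label{onesign}
\parbox{0.85\textwidth}{In the basis $b_e$, the line of $\xi(y)$ is spanned
by a non-negative column if $y$ is in the closure of the front arc of $e$, and
the hyperplane of $\xi(x)$ is the kernel of a non-negative row if $x$ is not
in the front arc.}
\end{equation}
For the hyperplane, take the last row of $b_f^{-1}b_e$, where $f^l=x$ and
$f^r=e^r$; the case $x=e^r$ is clear.

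A continuous semialgebraic function on a closed semialgebraic subset of a
Euclidean space has polynomial growth \cite[Proposition 2.6.2]{BCR}. Applying
this to a function and to its inverse, we get:

\begin{lemma}\label{semialgebraic}
Let $\varphi$ be a continuous semialgebraic function on a closed semialgebraic
set $S$, and let $z$ be a moderate sequence in $S$. Then $\varphi(z)$ is
moderate. If $\varphi$ has no zeros, then $v(\varphi(z))$ is finite.
\end{lemma}

The adjoint representation realizes $\cH$ as a closed semialgebraic set, on
which attracting flags are continuous semialgebraic functions. We only use
geodesics whose endpoints are fixed by non-trivial elements of $\Gamma$. For
these we take $b_e$ to be a basis with columns of equal length, or the
translate of such a basis by some $\rho(\gamma)$. The absolute values of the
minors of $b_e$ and of $b_e^{-1}b_f$ are then continuous semialgebraic
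functions on $\cH$. In particular, $b_e$ is moderate if $\rho$ is.

\subsection{Two properties of $\partial\Hit$}

If $\rho$ is a moderate sequence in $\cH$ then, all the eigenvalues having the
same sign,
\begin{equation}\label{tracelength}
L^\rho_1(\gamma)+\dots+L^\rho_k(\gamma)=v(\tr\Lambda^k\rho(\gamma)).
\end{equation}
We say that $L$ is \emph{regular} at $\gamma$ if the $L_i(\gamma)$ are
pairwise distinct. For subsets $I,J\subset\{1,\dots,n\}$ of the same size,
$h_{I,J}$ denotes the corresponding minor of a matrix $h$.

\begin{lemma}\label{regular}
Let $\gamma_0\in\Gamma$ represent a non-separating simple closed curve. The
classes which are regular at $\gamma_0$ form an open dense subset of
$\partial\Hit$.
\end{lemma}
\begin{proof}
Openness is clear. Let $\rho$ be a moderate sequence in $\cH$. Choose a simple
closed geodesic which meets the geodesic of $\gamma_0$ exactly once,
co-oriented so that $\gamma_0$ crosses it positively. Given a traceless
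diagonal matrix $w$, put $z_e=b_e\exp(tw)b_e^{-1}$ and $z_{\bar e}=z_e^{-1}$
for each lift $e$ of this geodesic. The bent representation is
$\rho^w(\gamma)=z_{e_1}\cdots z_{e_q}\rho(\gamma)$, where $e_1<\dots<e_q$ are
the lifts, co-oriented in the direction of travel, crossed by the segment from
a base point to its image under $\gamma$. By continuity in $w$, it is a
sequence in $\cH$, and it is moderate.

If the axis of $\gamma$ crosses no lift, then $L^{\rho^w}(\gamma)$ does not
depend on $w$. Otherwise, taking the base point on the axis, we see that
$\rho^w(\gamma)$ is conjugate to
$$\exp(tw_1)h_1\cdots\exp(tw_q)h_q,$$
where the $w_i$ are diagonal and linear in $w$, $h_i=b_{e_i}^{-1}b_{e_{i+1}}$
for $i<q$, and $h_q=b_{e_q}^{-1}\rho(\gamma)b_{e_1}$. The $h_i$ are totally
non-negative. By the Cauchy--Binet formula, $v(\tr\Lambda^k\rho^w(\gamma))$ is
therefore the maximum of finitely many affine functions of $w$. By
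\eqref{tracelength}, $L^{\rho^w}\to L^\rho$ as $w\to0$.

For $\gamma_0$ we have $q=1$ and $w_1=w$. So, near each point of a dense open
set of values of $w$, the function $v(\tr\Lambda^k\rho^w(\gamma_0))$ is
$\sum_{i\in I_k}w_{ii}$ plus a constant, for some subsets $I_k$ with
$|I_k|=k$. There, $L_k^{\rho^w}(\gamma_0)-L_{k+1}^{\rho^w}(\gamma_0)$ is affine
with coefficient vector
$2\cdot\mathbf 1_{I_k}-\mathbf 1_{I_{k-1}}-\mathbf 1_{I_{k+1}}$. The entries of
this vector add up to zero, and those indexed by $I_{k+1}\setminus I_{k-1}$
are odd. Hence the function is not constant, and $L^{\rho^w}$ is regular at
$\gamma_0$ for a dense set of $w$.
\end{proof}

The second property will serve to recognize points outside $\partial\Hit$.

\begin{lemma}\label{criterion}
Let $[L]\in\partial\Hit$ be regular at two non-commuting elements $\gamma$ and
$\eta$. Then $L_1(\gamma^N\eta^N)-NL_1(\gamma)-NL_1(\eta)$ is bounded below as
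$N\to+\infty$.
\end{lemma}
\begin{proof}
Write $L=L^\rho$ with $\rho$ moderate in $\cH$. Let
$\rho(\gamma)=\sum a_i\Pi_i$ and $\rho(\eta)=\sum a'_k\Pi'_k$ be the spectral
decompositions, ordered by decreasing moduli. Then
$$\tr\rho(\gamma^N\eta^N)=\pm\sum_{i,k}(a_ia'_k)^N\tr(\Pi_i\Pi'_k).$$
By transversality, $\tr(\Pi_1\Pi'_1)$ has no zeros on $\cH$. By Lemma
\ref{semialgebraic} it has finite order, and the other coefficients are
moderate. For large $N$ the term $i=k=1$ thus has larger order than all the
others, and the expression in the statement equals $v(\tr(\Pi_1\Pi_1'))$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Folded representations and topological classification}\label{folding}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Folded representations}

Choose a geodesic pants decomposition of $X$ in which no curve separates. Such
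decompositions correspond to trivalent graphs without bridges, and any given
non-separating simple closed geodesic belongs to one. Each pair of pants then
has three distinct boundary curves. Cut it into two ideal triangles by three
geodesics which join the boundary curves in pairs, always spiralling to the
left. The preimage of this lamination in $\HH^2$ has two kinds of
\emph{leaves}: the lifts of the pants curves, called \emph{axes}, and the
\emph{isolated} leaves. Their endpoints are the \emph{vertices}, and are dense
in $S^1$. The complementary regions are the \emph{triangles}.

For an axis $c$, let $\gamma_c$ be the generator of its stabilizer which
translates from $c^l$ to $c^r$. Spiralling to the left means that the
triangles with vertex $c^l$ lie behind $c$, and those with vertex $c^r$ lie in
front of $c$. They form the \emph{back fan} and the \emph{front fan} of $c$.
We co-orient the leaves between consecutive triangles so that $e<c$ in the
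back fan and $c<e$ in the front fan. The element $\gamma_c$ moves each fan
forward by two triangles.

If $m$ is a diagonal matrix, $m^\rev$ denotes the matrix with the same entries
in reverse order.

\begin{definition}
A \emph{folding datum} $m$ assigns to each leaf $e$ an element
$m_e=\diag(\pm1,\dots,\pm1)\in G$, in such a way that:
\begin{itemize}
\item $m_{\gamma e}=m_e$ for $\gamma\in\Gamma$, and $m_{\bar e}=m_e^\rev$;
\item for each axis $c$, the product of the $m_e$ over two consecutive leaves
is the same element $m_c^*\in G$ in the back fan and in the front fan.
\end{itemize}
The datum is \emph{twisted} if, for some isolated leaf $e$, the first and last
entries of $m_e$ are different. The trivial datum is denoted by $1$.
\end{definition}

Let $H=\diag\bigl(-\frac{n-1}2,-\frac{n-3}2,\dots,\frac{n-1}2\bigr)$. Given
$\rho\in\cH$, a datum $m$ and numbers $s,r\geq0$, put
$$d_e=m_e\exp(sH),\qquad d_c=m_c\exp(rH),\qquad\Delta_c=m_c^*\exp(2sH),$$
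for isolated leaves $e$ and axes $c$. On isolated leaves we choose the adapted
bases equivariantly. We now define elements $Z(T,T')\in G$, for all triangles
$T,T'$, such that
\begin{equation}\label{cocycle}
Z(T,T')Z(T',T'')=Z(T,T''),\qquad
Z(\gamma T,\gamma T')=\rho(\gamma)Z(T,T')\rho(\gamma)^{-1}.
\end{equation}

If $T$ and $T'$ are adjacent along $e$, with $T$ behind, put
$Z(T,T')=b_ed_eb_e^{-1}$. Reversing $e$ inverts this element. Since the dual
graph of each lifted pair of pants is a tree, this defines $Z$ on the pairs of
triangles which are not separated by an axis.

For each axis $c$, choose $T_c$ in the back fan and $T_c'$ in the front fan.
We require that $(T_{\bar c},T'_{\bar c})=(T'_c,T_c)$, and that the choice be
equivariant up to translating both triangles by the same power of $\gamma_c$.
Let us work in the basis $b_c$ and drop the index $c$ from $T_c$, $T_c'$,
$\gamma_c$ and $\Delta_c$. The matrix $D=\Delta\rho(\gamma)$ is diagonal, with
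entries of strictly increasing moduli. By Lemma \ref{adapted}, the matrices
$Z(T,\gamma T)\rho(\gamma)$ and $Z(T',\gamma T')\rho(\gamma)$ are respectively
upper and lower triangular, both with diagonal $D$. Write them as $UDU^{-1}$
and $U'^{-1}DU'$, with $U$ upper and $U'$ lower unitriangular. Then
\begin{equation}\label{fans}
\begin{split}
Z(T,\gamma^NT)\,\Delta^{-N}&=U\,(D^NU^{-1}D^{-N}),\\
\Delta^{-N}Z(\gamma^{-N}T',T')&=(D^{-N}U'^{-1}D^N)\,U',
\end{split}
\end{equation}
and the factors in parentheses tend to $I$ as $N\to+\infty$. We define
\begin{equation}\label{across}
Z(T,T')=Ud_cU'=\lim_{N\to+\infty}
Z(T,\gamma^NT)\,d_c\Delta^{-2N}\,Z(\gamma^{-N}T',T').
\end{equation}
This matrix conjugates $U'^{-1}DU'$ into $UDU^{-1}$, which is precisely the
equivariance under $\gamma_c$. The lifted pairs of pants also form a tree, so
$Z$ extends uniquely to a solution of \eqref{cocycle}.

\begin{definition}
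Fix a triangle $T_0$. The \emph{folded representation} associated to
$(\rho,m,s,r)$ is $\sigma(\gamma)=Z(T_0,\gamma T_0)\rho(\gamma)$.
\end{definition}

It depends continuously on $(\rho,s,r)\in\cH\times[0,\infty)^2$, so the
component in which it lies depends only on $m$. For $m=1$ it belongs to $\cH$,
and it equals $\rho$ if moreover $s=r=0$. For every axis,
\begin{equation}\label{eigenbasis}
\sigma(\gamma_c)=P_cDP_c^{-1},\qquad\text{where }P_c=Z(T_0,T_c)\,b_c\,U.
\end{equation}

\subsection{Folded representations in each component}

\begin{proposition}\label{realization}
Let $\cC\neq\Hit$ be a component of $\cR$. For a suitable pants decomposition,
there is a twisted folding datum whose folded representations lie in $\cC$.
\end{proposition}
\begin{proof}
By Theorem \ref{components}, it is enough to obtain non-Hitchin
representations of every type. We take $s=r=0$ and fix a lift of $\rho$ to
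$\SL(n,\R)$.

First consider the effect of multiplying $m_c$ by a diagonal matrix of signs
$m'$ along one pants curve. By \eqref{across}, this bends $\sigma$ along that
curve by $P_cm'P_c^{-1}$. The curve does not separate so, up to conjugation
and for suitable standard generators with $A_1=\sigma(\gamma_c)$, the only
change is that $B_1$ becomes $B_1P_cm'P_c^{-1}$. Hence $\delta$ is unchanged.
If $n$ is even and $\det m'=-1$, then $\mu_1$ changes by the class dual to the
curve. If $\det m'=1$ and $w_2$ is defined, then $w_2$ changes by the
commutator of lifts of $D$ and $m'$ to the universal cover of $\SL(n,\R)$.

\emph{The types with $\mu_1=0$ and $\delta=I$.} Choose an oriented embedded
cycle in the dual graph of the pants decomposition. In each pair of pants of
the cycle, take the isolated leaf going from the incoming curve to the
outgoing one. Co-orient its lifts $e$ so that $e^l$ is the initial point, and
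give them the label $m_0=\diag(-1,-1,1,\dots,1)$. Their reverses get
$m_0^\rev$, and all other leaves get $I$. Let $c$ be an axis over a curve of
the cycle. Each of its fans contains one orbit of labelled leaves, and one of
$c^l,c^r$ is an initial point of these leaves while the other is a terminal
point. So both fans carry $m_0$, or both carry $m_0^\rev$. We have thus a
folding datum, which is twisted because $n\geq3$.

All these identities hold in $\SL(n,\R)$, so $\sigma$ lifts to $\SL(n,\R)$. It
is not Hitchin, since $D$ has entries of both signs. Now co-orient $c$ so that
$m_c^*=m_0$, and multiply $m_c$ by $m'=\diag(1,-1,-1,1,\dots,1)$. The matrix
$D$ is joined to $\pm m_0$ by a path of diagonal matrices, and the lifts
$e_1e_2$ and $e_2e_3$ of $m_0$ and $m'$ to $\Spin(n)$ anticommute. So this
operation changes $w_2$, and both values are attained.

\emph{A datum with $\delta=-I$, for $n$ even.} Let
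$J=\diag(1,-1,\dots,1,-1)$, so that $J^\rev=-J$. Choose one pair of pants $Y$
and colour its two triangles black and white. Give the label $J$ to its three
isolated leaves, co-oriented from white to black, and the label $I$ to all
other leaves. In a fan of $Y$, consecutive leaves carry $J$ and $-J$, with
product $-I$. So we have a twisted datum, with all $m_c^*$ trivial in $G$.

Computing with matrices, we get a linear lift of $\sigma$ over $Y$ whose
eigenvalues on the three boundary curves are the negatives of those of $\rho$.
Over each component of $X\setminus Y$, $\sigma$ is conjugate to $\rho$, and we
use the lift of $\rho$. A lift of $\sigma$ over $X$ would differ from these
lifts by $\{\pm1\}$-valued characters on $Y$ and on $X\setminus Y$, taking
opposite values on each of the three curves. This is impossible, because the
product of the three values is $1$ on both sides. Hence $\delta=-I$.

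\emph{The remaining types, for $n$ even.} In both constructions $\mu_1$
vanishes on the pants curves, since $\det D>0$. These curves span a Lagrangian
subspace of $H_1(X,\Z_2)$, so $\mu_1$ is dual to a sum of them. The class
$\mu_1(\cC)$ is either zero or dual to a non-separating simple closed curve,
which we include in the decomposition. Multiplying $m_c$ by
$\diag(-1,1,\dots,1)$ along suitable curves, we turn $\mu_1$ into
$\mu_1(\cC)$. This affects neither $\delta$ nor the labels of isolated leaves.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Limits of folded representations}\label{limits}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $\rho$ is a fixed moderate sequence in $\cH$ such that
$L^\rho$ is regular at all the $\gamma_c$. Let $\kappa>0$ be the smallest of
the gaps $L^\rho_i(\gamma_c)-L^\rho_{i+1}(\gamma_c)$.

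A \emph{parameter} is a sequence $p_j=(s_j,r_j)$ in $[0,1]^2$, and its
$\omega$-limit is written $p=(s,r)$. A point of the square is identified with
the corresponding constant sequence. Given a datum $m$ and a parameter, let
$\sigma=\sigma^m$ be the sequence of folded representations associated to
$(\rho_j,m,t_js_j,t_jr_j)$.

\subsection{Generic parameters}

Only finitely many axes separate two given triangles $T$ and $T'$. Let
$Z_N(T,T')$ be the result of replacing, in the product which defines
$Z(T,T')$, each limit \eqref{across} by its $N$-th term.

We have $v(D_i/D_k)\leq-\kappa$ for $i<k$. The entries of $U$ and $U'$ are
polynomials in moderate quantities and in the $(1-D_i/D_k)^{-1}$, which have
order zero. So $U$, $U'$, $Z(T,T')$, $P_c$ and $\sigma$ are moderate. By
\eqref{fans}, with suitable signs for the representing matrices,
\begin{equation}\label{error}
v\bigl(Z(T,T')-Z_N(T,T')\bigr)\leq K-\kappa N,
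\end{equation}
where $K$ depends on $T$ and $T'$, but not on $N$, $m$ or the parameter.

Consider the leaves which separate $T$ from $T'$. For each axis $c$ among
them, discard the isolated leaves lying between $\gamma_c^NT_c$ and
$\gamma_c^{-N}T_c'$. The remaining ones, $e_1<\dots<e_q$, are the
\emph{retained} leaves. For $N$ large,
\begin{equation}\label{truncation}
Z_N(T,T')=b_{e_1}\,d_1h_1d_2\cdots h_{q-1}d_q\,b_{e_q}^{-1}.
\end{equation}
Here $h_i=b_{e_i}^{-1}b_{e_{i+1}}$ is totally non-negative, and
$d_i=m_{e_i}\exp(t_j\tau_i(p_j)H)$, with
$$\tau_i(s,r)=\begin{cases}s&\text{if $e_i$ is isolated,}\\
r-4Ns&\text{if $e_i$ is an axis.}\end{cases}$$

\begin{definition}
A \emph{state sum} is an expression of the form
$$\tr\Lambda^k(d_1h_1\cdots d_qh_q)\qquad\text{or}\qquad
\alpha\,d_1h_1\cdots h_{q-1}d_q\,\beta,$$
where the $d_i$ are as above, the $h_i$ are invertible and totally
non-negative, $\alpha$ is a non-negative row and $\beta$ is a non-negative
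column. The $h_i$, $\alpha$ and $\beta$ are required to be moderate, and
independent of $m$ and of the parameter.
\end{definition}

In the second case we put $k=1$. A \emph{state} is a sequence
$\bI=(I_1,\dots,I_q)$ of $k$-element subsets of $\{1,\dots,n\}$. The
Cauchy--Binet formula expands a state sum as $\sum_\bI m(\bI)w(\bI)$, where
$m(\bI)=\prod_i(m_{e_i})_{I_i,I_i}$ is a sign and $w(\bI)\geq0$ does not
depend on $m$. The \emph{weight} of $\bI$ is
\begin{equation}\label{weight}
W_\bI(p)=v(w(\bI))=\sum_i\tau_i(p)H(I_i)+\sum_iv\bigl((h_i)_{I_i,I_{i+1}}\bigr),
\end{equation}
where $H(I)=\sum_{a\in I}H_{aa}$. In the first case $I_{q+1}=I_1$, and in the
second one we must add $v(\alpha_{I_1})+v(\beta_{I_q})$. The weight is an
affine function of $p$, or is identically $-\infty$. A state is
\emph{optimal} at $p$ if its weight is finite and maximal.

Only countably many state sums will occur. We say that $p\in(0,1)^2$ is
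\emph{generic} if, in each of them, distinct affine functions $W_\bI$ take
distinct values at $p$. This excludes countably many lines.

Write subsets as increasing sequences and order them entry by entry. Let
$I\vee J$ and $I\wedge J$ be the entrywise maximum and minimum. These notions
extend to states, term by term.

\begin{lemma}\label{lattice}
For any two states,
$$W_{\bI\vee\bJ}+W_{\bI\wedge\bJ}\geq W_\bI+W_\bJ.$$
At a generic point, a state sum has at most one optimal state.
\end{lemma}
\begin{proof}
We claim that every invertible totally non-negative matrix $h$ satisfies
\begin{equation}\label{mtp}
h_{I,J}\,h_{I',J'}\leq K_n\,h_{I\vee I',J\vee J'}\,h_{I\wedge I',J\wedge J'},
\end{equation}
with $K_n$ depending only on $n$. For subsets with one element this holds with
constant $1$, being either an equality or the non-negativity of a minor of
size two. If $h$ is bidiagonal, each of its minors is the product of the
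diagonal entries of the corresponding submatrix, so \eqref{mtp} again holds
with constant $1$. In general, $h$ is a product of at most $n^2$ non-negative
bidiagonal matrices, by the Loewner--Whitney theorem (see \cite{FZ}). By
Cauchy--Binet, each minor of $h$ is then a sum of a bounded number of
non-negative terms, indexed by sequences of subsets. Take the largest terms of
$h_{I,J}$ and of $h_{I',J'}$. Their product is at most the product of the
terms indexed by the maximum and the minimum of the two sequences. This proves
\eqref{mtp}.

So the second sum in \eqref{weight} satisfies the required inequality. The
other terms satisfy it with equality.

If there are two distinct optimal states, their minimum and maximum are
therefore optimal as well. We may thus assume that the two states satisfy
$\bI\leq\bJ$. Since $H(I)$ is strictly increasing in $I$, the linear part of
$W_\bJ-W_\bI$ is $as+a'(r-4Ns)$, with $a,a'\geq0$ not both zero. Hence
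$W_\bI\neq W_\bJ$, and $p$ is not generic.
\end{proof}

We now describe the quantities to which this lemma will be applied. Each
vertex $x$ is $c^l$ for a unique axis $c$. Put $T_x=T_c$, let $u(x)$ be the
first column of $P_c$, and let $\phi(x)$ be the last row of $P_c^{-1}$. By
\eqref{eigenbasis}, $u(x)$ spans the attracting line of
$\sigma(\gamma_c^{-1})$, and the kernel of $\phi(x)$ is the repelling
hyperplane of $\sigma(\gamma_c)$. They are also the line and the hyperplane of
the flag $Z(T_0,T)\xi(x)$, for any triangle $T$ with vertex $x$, where $\xi$
is the flag map of $\rho$. We write $\langle x,y\rangle=\phi(x)u(y)$.

By a \emph{coefficient} we mean one of the following quantities $F=F^m$:
\begin{enumerate}
\item $\tr\Lambda^k\sigma(\gamma)$, where $\gamma$ is not a power of any
$\gamma_c$;
\item $\langle x,y\rangle$, where $x\neq y$ are vertices;
\item an entry of $P_c^{-1}u(y)$, where $y$ is a vertex in the front arc of
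the axis $c$.
\end{enumerate}

For $N$ large, each coefficient is approximated, up to an overall sign, by a
state sum $F_N$. In case (1), choose a triangle $T$ whose interior meets the
translation axis of $\gamma$. Then $\sigma(\gamma)$ is conjugate to
$Z(T,\gamma T)\rho(\gamma)$, and we use \eqref{truncation}. Since
$e_q<\gamma e_1$, the last matrix $h_q=b_{e_q}^{-1}\rho(\gamma)b_{e_1}$ is
totally non-negative. In case (2), apply \eqref{truncation} to $Z(T_x,T_y)$;
the row $\alpha$ and the column $\beta$ are non-negative by \eqref{onesign}.
(If $T_x=T_y$, the sum has a single term.) In case (3), $P_c^{-1}u(y)$ is the
image of a vector spanning the line of $\xi(y)$ under
$d_cU'b_c^{-1}Z(T_c',T_y)$. By \eqref{fans}, this matrix is approximated by
$d_c\Delta_c^{-N}b_c^{-1}Z_N(\gamma_c^{-N}T_c',T_y)$. We get a state sum
multiplied by an entry of $d_c\Delta_c^{-N}$, and this factor only adds the
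same linear function to all the weights. In all three cases,
$v(F-F_N)\leq K-\kappa N$, as in \eqref{error}.

\begin{proposition}\label{dominant}
For each coefficient $F$ there is a continuous function $W:[0,1]^2\to\R$ such
that the following holds for all large $N$, uniformly in the datum and in the
parameter.
\begin{enumerate}
\item The maximal weight in $F_N$ is $W(p)$, and $v(F^1)=W(p)$.
\item If $F_N$ has a unique optimal state $\bI$ at $p$, then $F^m$ differs
from the term of $F^m_N$ indexed by $\bI$ by a quantity of order less than
$W(p)$. In particular, $v(F^m)=W(p)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For the trivial datum, the folded representation of Section \ref{folding} is
Hitchin. So $F^1$ never vanishes: in case (1) because the eigenvalues have the
same sign, in case (2) by transversality, and in case (3) because the first
column of a matrix in $U^-_{>0}$ has no zero entry. Moreover, $|F^1|$ is a
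continuous semialgebraic function of
$(\rho,e^{s/2},e^{r/2})\in\cH\times[1,\infty)^2$. By Lemma
\ref{semialgebraic}, its order $W(p)$ at a constant parameter $p$ is finite.

Let $W_N(p)$ be the maximal weight in $F_N$. All the terms of $F^1_N$ have the
same sign, so $v(F^1_N)=W_N(p)$. It follows that $W(p)=W_N(p)$ as soon as one
of the two exceeds $K-\kappa N$. At a given point this happens for some $N$,
and then it also happens nearby, because $W_N$ is continuous. Hence $W$ is
continuous. Both statements now hold for all $N$ with $K-\kappa N<\min W$.
\end{proof}

\begin{corollary}\label{samelength}
The function $L^p=L^{\sigma^1}$ depends only on $p$, does so continuously, and
$L^0=L^\rho$. If $p$ is generic, then $L^{\sigma^m}=L^p$ for every datum $m$.
Given moreover a finite set $E\subset\Gamma$, there is a neighbourhood of $p$
such that $L^{\sigma^m}$ and $L^{p'}$ agree on $E$ for all parameters whose
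limit $p'$ lies in it.
\end{corollary}
\begin{proof}
On the powers of the $\gamma_c$, everything follows from \eqref{eigenbasis}.
On the other elements, use \eqref{tracelength}, Lemma \ref{lattice} and
Proposition \ref{dominant}, and note that having a unique optimal state is an
open condition on $p$.
\end{proof}

\subsection{Singular parameters}

Our aim is now to show that, for a twisted datum, the pairings
$\langle x,y\rangle$ cannot all stay away from zero when the parameter varies.
We need two continuity properties of $u$, one at the vertices and one at the
other points of $S^1$.

\begin{lemma}\label{vertex}
Let $p$ be generic and let $y_\infty$ be a vertex. There are scalars $a(y)$
such that $v\bigl(a(y)u(y)-u(y_\infty)\bigr)\to-\infty$ as the vertex $y$ tends
to $y_\infty$.
\end{lemma}
\begin{proof}
Let $c$ be an axis and, for $y$ in its front arc, write
$P_c^{-1}u(y)=(y_1,\dots,y_n)$. Using both co-orientations of $c$, it is
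enough to prove that $v(y_i/y_n)\to-\infty$ for $i<n$ as $y\to c^r$, and that
$v(y_i/y_1)\to-\infty$ for $i>1$ as $y\to c^l$. We prove the first statement,
the second being symmetric.

By Lemma \ref{lattice} and Proposition \ref{dominant}, these orders are finite
and do not depend on $m$. So we may take $m=1$. Then $\sigma$ is Hitchin and,
up to a diagonal matrix, $P_c$ is its basis adapted to $c$. Apply Lemma
\ref{adapted} to $\sigma$, to $c$ and to the geodesic joining two points of
the front arc. The minors of size two in the first and last columns show that
$|y_i/y_n|$ does not increase when $y$ moves towards $c^r$. Finally, replacing
$y$ by $\gamma_cy$ multiplies $y_i/y_n$ by $D_i/D_n$, whose order is at most
$-\kappa$.
\end{proof}

For vertices with $\{x,x'\}\cap\{y,y'\}=\emptyset$, consider the cross ratio
$$[x,x';y,y']=\frac{\langle x,y\rangle\langle x',y'\rangle}
{\langle x,y'\rangle\langle x',y\rangle}.$$

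\begin{lemma}\label{nonvertex}
Let $Q\subset(0,1)^2$ be an open square, let $x,x'$ be vertices, and suppose
that $y_\infty\in S^1$ is not a vertex. Then $y_\infty$ has a neighbourhood
such that, for any two vertices $y,y'$ in it, $[x,x';y,y']$ is positive at
some generic point of $Q$.
\end{lemma}
\begin{proof}
Consider the leaves crossed by a ray ending at $y_\infty$. The lamination is
closed, its complement consists of ideal triangles, and $y_\infty$ is not a
vertex. So the front arcs of these leaves form a basis of neighbourhoods of
$y_\infty$. We start the ray so late that $x$ and $x'$ lie outside their
closures. If the ray crosses only finitely many axes, we start it after the
last one.

Call a \emph{turn} three consecutive isolated leaves of the ray, the first and
the third of which have no common endpoint. There are infinitely many turns.
Indeed, between two successive axes, consecutive leaves share at first their
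right endpoints and at the end their left endpoints. If there were no axes and
only finitely many turns, the leaves would eventually have a common vertex,
which would be $y_\infty$.

For a turn, all the entries of $h_1h_2$ are positive, by Lemma \ref{adapted},
hence of finite order. There are finitely many turns modulo $\Gamma$. So there
is $K_0$ such that, for $m=1$, all the entries of $d_1h_1d_2h_2d_3$ have order
in $[-K_0,K_0]$, for every turn and every $p$.

Let $\ell$ be the side of $Q$ and choose $M>8K_0/\ell$. Take two disjoint
turns separated by at least $M$ axes or, if the ray crosses no axes, by at
least $M$ isolated leaves. Let $f$ be the first leaf of the first turn and
$f'$ the last leaf of the second. We will show that the front arc of $f'$ is
the required neighbourhood.

Let $y,y'$ be vertices in it. Take $N$ so large that both turns are retained
and that Proposition \ref{dominant} applies to the four pairings. Let
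$f=e_1<\dots<e_q=f'$ be the retained leaves from $f$ to $f'$, and put
$$A=d_1h_1\cdots h_{q-1}d_q.$$
The entry $A_{ik}$ is a state sum over the sequences of indices going from $i$
to $k$. Let $W_{ik}(p)$ be its maximal weight. Since $A$ begins and ends with
a turn, these weights are finite and
\begin{equation}\label{bounded}
|W_{nn}(p)-W_{11}(p)|\leq4K_0.
\end{equation}

Let $p$ be generic, and let $\bI^-$, $\bI$ and $\bI^+$ be the optimal states
of $A_{11}$, $A_{ik}$ and $A_{nn}$. The state $\bI\wedge\bI^-$ goes from $1$
to $1$, and $\bI\vee\bI^-$ goes from $i$ to $k$. By the inequality of Lemma
\ref{lattice}, applied to the sum of all the entries of $A$, both are optimal.
By uniqueness, $\bI\wedge\bI^-=\bI^-$. Arguing likewise with $\bI^+$, we get
\begin{equation}\label{sandwich}
\bI^-\leq\bI\leq\bI^+.
\end{equation}

We claim that, at some generic point of $Q$, the states $\bI^-$ and $\bI^+$
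agree on some leaf $e_a$. If not, $I_a^+\geq I_a^-+1$ for all $a$ and all
generic $p\in Q$. By \eqref{weight}, at these points $W_{nn}-W_{11}$ has
derivative at least $M$ with respect to $r$ if the ray crosses axes, and with
respect to $s$ if it does not. Take the segment of length $\ell$ in $Q$ which
has that direction and passes through a generic point. All but countably many
of its points are generic, and $W_{nn}-W_{11}$ is continuous and piecewise
affine. So this function increases by at least $M\ell>8K_0$ along the segment,
contradicting \eqref{bounded}.

Fix such a point and such a leaf. Each of the four pairings is approximated by
the product of a row depending only on its first vertex, of $A$, and of a
column depending only on its second vertex. In particular, the overall signs
cancel in the cross ratio. The optimal state of each pairing restricts to the
optimal state of an entry of $A$. By \eqref{sandwich}, the four optimal states
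therefore take the same value on $e_a$. By uniqueness, the part before $e_a$
depends only on the first vertex, and the part after $e_a$ only on the second.
Hence the product of the four signs $m(\bI)$ is $1$, and the cross ratio is
positive by Proposition \ref{dominant}.
\end{proof}

\begin{proposition}\label{vanishing}
Let $m$ be twisted and let $Q\subset(0,1)^2$ be an open square. There are
vertices $x\neq y$ and a parameter with values in $Q$ for which
$\langle x,y\rangle=0$ for $\omega$-almost all $j$.
\end{proposition}
\begin{proof}
Suppose not. Then, for each pair $x\neq y$ and $\omega$-almost all $j$, the
pairing $\langle x,y\rangle$ does not vanish as $p_j$ ranges over $Q$. Since
$Q$ is connected, each cross ratio has the same sign at all points of $Q$.

Fix a generic point of $Q$ and two vertices $x,x'$. We claim that every
$y_\infty\in S^1\setminus\{x,x'\}$ has a neighbourhood on whose vertices $y$
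the sign of $\langle x,y\rangle/\langle x',y\rangle$ is constant. If
$y_\infty$ is a vertex, this follows from Lemma \ref{vertex}, because
$\langle x,y_\infty\rangle$ and $\langle x',y_\infty\rangle$ have finite
order. Otherwise it follows from Lemma \ref{nonvertex} and the previous
paragraph. As the vertices are dense, we conclude that
\begin{equation}\label{positive}
[x,x';y,y']>0\quad\text{if $y$ and $y'$ are in the same component of
$S^1\setminus\{x,x'\}$.}
\end{equation}

Let $e$ be an isolated leaf such that the first and last entries of $m_e$
differ. Let $T$ and $T'$ be the triangles behind and in front of it, with
third vertices $x$ and $y$, and use the basis $Z(T_0,T)b_e$. Up to scalars,
$u(e^l)$ and $u(e^r)$ are the first and last basis vectors, while $\phi(e^l)$
and $\phi(e^r)$ are the last and first coordinates. By \eqref{onesign}, again
up to scalars, $\phi(x)=\alpha$ and $u(y)=d_e\beta$ with $\alpha$ and $\beta$
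non-negative. Therefore
$$[x,e^l;y,e^r]=\frac{\alpha d_e\beta}{\alpha_n(d_e)_{nn}\beta_n}
\qquad\text{and}\qquad
[x,e^r;y,e^l]=\frac{\alpha d_e\beta}{\alpha_1(d_e)_{11}\beta_1}$$
have opposite signs. But $e^l,y,e^r,x$ are in cyclic order, so both are
positive by \eqref{positive}. This is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Boundaries of the connected components}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We can now put together the results of Sections \ref{folding} and
\ref{limits}.

\begin{theorem}\label{main}
Let $n\geq3$ and $g\geq2$, and let $\cC\neq\Hit$ be a connected component of
$\cR$. Then $\partial\Hit$ is a closed nowhere dense subset of $\partial\cC$.
More precisely,
\begin{enumerate}
\item $\partial\Hit\subset\partial\cC$;
\item every neighbourhood of a point of $\partial\Hit$ meets
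$\partial\cC\setminus\partial\Hit$.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose a pants decomposition and a twisted datum $m$ as in Proposition
\ref{realization}. Let $\mathcal U$ be an open set of classes which meets
$\partial\Hit$. By Lemma \ref{regular}, it contains a point $[L^\rho]$, where
$\rho$ is a moderate sequence in $\cH$ and $L^\rho$ is regular at all the
pants curves. So Section \ref{limits} applies. There are a finite set
$E\subset\Gamma$ and $\varepsilon>0$ such that any function which is
$\varepsilon$-close to $L^\rho$ on $E$ is non-zero and has its class in
$\mathcal U$.

By Corollary \ref{samelength}, $L^p$ is $\varepsilon$-close to $L^\rho$ on $E$
for all $p$ near the origin. Fix a generic such $p$. Then
$[L^p]=[L^{\sigma^m}]$ lies in $\mathcal U\cap\partial\cC$. Since
$\partial\cC$ is closed and $\mathcal U$ is arbitrary, this proves (1).

Now take an open square $Q$ around $p$, so small that $L^{\sigma^m}$ is
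$\varepsilon$-close to $L^\rho$ on $E$ for every parameter with values in $Q$.
This is possible by the last statement of Corollary \ref{samelength}. Choose
the vertices $x\neq y$ and the parameter given by Proposition \ref{vanishing},
and let $L=L^{\sigma^m}$. Then $[L]\in\mathcal U\cap\partial\cC$.

Write $x=c^l$ and $y=c'^{\,l}$, and put $\gamma=\gamma_c$ and
$\eta=\gamma_{c'}^{-1}$. By \eqref{eigenbasis}, $L$ is regular at $\gamma$ and
at $\eta$, with gaps at least $\kappa$, and the spectral projections $\Pi_i$
of $\sigma(\gamma)$ and $\Pi'_k$ of $\sigma(\eta)$ are moderate. The equation
$\langle x,y\rangle=0$ says that the attracting line of $\sigma(\eta)$ lies in
the repelling hyperplane of $\sigma(\gamma)$, that is, $\Pi_1\Pi_1'=0$. This
excludes $\eta=\gamma$, and $x\neq y$ excludes $\eta=\gamma^{-1}$. So the
primitive elements $\gamma$ and $\eta$ do not commute. In the expansion of
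$\sigma(\gamma)^N\sigma(\eta)^N$ in the products $\Pi_i\Pi'_k$ the leading
term is missing, hence
$$L_1(\gamma^N\eta^N)\leq v\bigl(\sigma(\gamma^N\eta^N)\bigr)
\leq NL_1(\gamma)+NL_1(\eta)-\kappa N+K,$$
with $K$ independent of $N$. By Lemma \ref{criterion},
$[L]\notin\partial\Hit$. This proves (2). Since $\partial\Hit$ is closed, it
is nowhere dense in $\partial\cC$.
\end{proof}

\begin{corollary}\label{connected}
For $n\geq3$ and $g\geq2$, the intersection of the closures in $\overline\cR$
of all the components of $\cR$ is $\partial\Hit$, and $\overline\cR$ is
connected.
\end{corollary}
\begin{proof}
The first statement follows from Theorem \ref{main}(1). The closures are
connected and cover $\overline\cR$, and $\partial\Hit$ is non-empty because
$\Hit$ is not compact.
\end{proof}

\begin{remark}
Both results also hold for $\SL(n,\R)$ and for $\PSL(n,\R)$, where there may
be several Hitchin components. Indeed, by path lifting, each component of the
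space of homomorphisms to one of these groups maps onto a component of
$\Hom(\Gamma,G)$, and this map preserves length functions. So all the Hitchin
components have the same boundary, and it is a closed nowhere dense subset of
the boundary of every non-Hitchin component.
\end{remark}

\end{document}
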